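\documentclass[journal,10pt,twocolumn,twoside]{IEEEtran}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\newcommand{\bR}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\sB}{\mathsf B}
\newcommand{\ps}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\sd}{sd}
\newcommand{\poly}{\mathrm{poly}}

\title{Ricochet: a Sampling Algorithm below the Square Root Barrier for Regularized Models over Large Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
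The Gibbs distribution of a regularized objective over an arbitrary graph is considered. The potentials are convex, piecewise linear plus quadratic, and may include hard constraints. Total variation posteriors and order polytopes are special cases. For a model of size $m$, the usual annealing schemes pass through about $\sqrt m$ intermediate distributions, and thus cost at least $m^{3/2}$. An algorithm, called ``Ricochet'', is shown to draw a sample in total time $m^{31/21+o(1)}=m^{3/2-1/42+o(1)}$, with a polylogarithmic dependence on the weights and on the accuracy. No warm start and no preprocessing are needed. The algorithm skips the first part of the annealing by means of minimum cost flows. It then follows a bouncing particle, preconditioned by trees that are learned from a few samples. The learning step rests on a sampled form of the Brascamp--Lieb inequality.
\end{abstract}

\section{Introduction}
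Trend filtering and inpainting over a graph $G=(V,E)$, $V=\{1,\ldots,N\}$, estimate a signal by minimizing $F(x)+R(x,\phi)$ over $\bR^V$. Here $F$ fits the data and
\[
R(x,\phi)=\sum_{\{i,j\}\in E}\phi_{\{i,j\}}(x(i),x(j))
\]
is a convex penalty, such as the Total Variation (TV) \cite{gtf}. The Snake algorithm of Salim, Bianchi and Hachem \cite{snake} was designed for this problem on large unstructured graphs. A minimizer carries no information on uncertainty, however. Posterior means and credible sets require samples from
\begin{equation}\label{gibbs}
\pi(dx)\propto\exp\big(-F(x)-R(x,\phi)\big)\,dx ,
\end{equation}
a task taken up for the TV in \cite{spla}.

We assume that $F$ is separable and that $\phi_{\{i,j\}}$ depends on $x(i)-x(j)$. Each term is convex, piecewise linear plus quadratic, and possibly restricted to an interval. Let $m$ be the size of the model. Minimization is then possible in time $m^{1+o(1)}$ by flow methods \cite{flow}. We ask how close sampling can come to this cost, uniformly over graphs, weights and data.

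The known samplers whose cost is insensitive to conditioning start from scratch by annealing. They go through at least about $\sqrt m$ intermediate distributions, as an interior point method does along its central path. Even with stages of linear cost, this leads to $m^{3/2}$ operations. We prove that this barrier can be broken: $m^{31/21+o(1)}$ operations suffice (Th.~\ref{main}). We do not reach almost linear time.

Let us place this result in the literature. The proximal Langevin method of \cite{spla} has a cost that is polynomial in the weights and in the inverse accuracy. Barrier-based samplers avoid this dependence. They originate in the Dikin walk \cite{dikin}, for which Kook and Vempala \cite{kv} built an annealing scheme on the barrier weight. For the uniform law on a polytope with $m$ facets, the best bound we know is due to Gu, Shi, Tian and Yang \cite{gsty}. It is $\tilde O(m)$ iterations of dense linear algebra. This would be quadratic even if each iteration took linear time. For linear extensions of a poset, Wang \cite{wang} recently lowered the $O(N^3\log N)$ bound of \cite{bd} to $O(N^2\log N)$, given an order oracle. Th.~\ref{main} is faster as soon as $m\le N^{1.35}$.

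Several ingredients are borrowed. The Gamma observations of Sec.~\ref{sec:prox} are those of \cite{gsty}. Our analysis of them is in the spirit of the transport arguments of \cite{ccsw,ac}. Gaussian sampling by perturbed minimization comes from \cite{py}. The particle is a local bouncy particle sampler \cite{bps}. The square root speed-up of kinetic dynamics is due to \cite{clw,el}, and was used for convex bodies in \cite{lpst}. Constraints are checked lazily, as in \cite{mv}, and preconditioning by low-stretch trees is classical for Laplacian systems. Lem.~\ref{sbl} is related to the quantile Brascamp--Lieb inequality of \cite{mp}.

\section{Outline of the approach and paper organization}
Sec.~\ref{sec:pb} states the problem as that of sampling a density $e^{-\Phi}$ on a polytope whose slacks $s_e$ are differences of coordinates. We interpolate through the laws $\pi_\alpha\propto e^{-\Phi}\prod_e s_e^\alpha$, the target being $\pi_0$.

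In Sec.~\ref{sec:prox}, we sample $\pi_\alpha$ directly, in time $m^{1+o(1)}/\alpha$. From there, about $\sqrt{\alpha m}$ annealing stages remain. A bouncing particle performs one stage at a cost equal to the sum over $e$ of its speed relative to the scale of $s_e$. With the preconditioner given by the barrier, this cost is $m/\sqrt\alpha$. The total is then $m^{3/2}$, whatever the value of $\alpha$.

To do better, one must find out which constraints really bind. For instance, let many variables $x(j)$ obey both $x(j)>0$ and $x(j)>t$, where $t$ is a variable that is typically positive. The two slacks have similar sizes, but the $x(j)$ must be moved together with $t$. In Sec.~\ref{sec:algo}, we give more weight to the constraints that are seen to be nearly tight along a short auxiliary run. A polylogarithmic number of such runs yields a valid preconditioner, and the cost of a stage drops to $m\alpha^{-9/20}$. The total becomes $m^{1+o(1)}/\alpha+m^{3/2}\alpha^{1/20}$, and we take $\alpha=m^{-10/21}$.

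Examples are given in Sec.~\ref{sec:ex}. The learning step is analyzed in Sec.~\ref{sec:prf}. Two technical proofs are deferred to the appendices.

\section{Problem and Main Result}\label{sec:pb}
\subsection{Problem}
Let $\cC$ (constraints) and $\cQ$ (quadratic terms) be disjoint index sets with $m$ elements in total. Put $s_e(x)=\ps{a_e,x}-b_e$ and
\begin{align*}
K&=\{x\in\bR^N: s_e(x)>0,\ e\in\cC\},\\
\Phi(x)&=\ps{c,x}+\tfrac12\textstyle\sum_{e\in\cQ}q_es_e(x)^2 .
\end{align*}
\begin{assumption}\label{ass}
The following holds for some $W\ge2$.
\begin{enumerate}
\item Each $\ps{a_e,x}$ has the form $\pm x(i)$ or $x(i)-x(j)$.
\item The constraints include $|x(i)|<W$ for all $i$, and $s_e(0)\ge1/W$ for $e\in\cC$.
\item $|b_e|\le W$, $\|c\|_\infty\le W$ and $q_e\in[1/W,W]$.
\end{enumerate}
\end{assumption}
For $\alpha\in[0,1]$, let $\pi_\alpha\propto e^{-\Phi}\prod_{e\in\cC}s_e^\alpha$ on $K$. We count operations on real numbers. Arithmetic, rounding, $\exp$, $\log$, and uniform or Gaussian draws have unit cost.

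\begin{theorem}\label{main}
Let Ass.~\ref{ass} hold, and let $\varepsilon\in(0,1/2)$. The Ricochet algorithm returns a point whose law is within total variation distance $\varepsilon$ of $\pi_0$. Its expected number of operations is
\[
m^{31/21+o(1)}\log^{O(1)}(W/\varepsilon).
\]
\end{theorem}

\subsection{Notations and tools}
Let $L=\lceil C_0\log(mW/\varepsilon)\rceil$, where $C_0$ is a large absolute constant. The constants $C,c>0$ do not depend on $C_0$. We write $a\lesssim b$ for $a\le CL^Cb$, also for the semidefinite order, and $\poly$ for $(mWL)^{C}$. A quantity is \emph{negligible} if it is at most $\poly\cdot e^{-cL}$. An event holds \emph{w.h.p.} if its complement has negligible probability.

A procedure produces a law \emph{at cost} $T$ if its output coincides with a variable of that law on an event $\mathcal E$ that holds w.h.p., and $\bE[\text{time}\cdot1_{\mathcal E}]\le T$. Errors and costs add up under composition.

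We use the following known facts.

(F1) \cite{lv} A real log-concave $\xi$ satisfies $\bP(|\xi-\bE\xi|\ge t\sd\xi)\le e^{1-t}$, $\bP(\xi\ge\bE\xi)\ge1/e$, and $\bP(\xi^2\le t^2\bE\xi^2)\le Ct$. If $\xi\ge0$, then $\bE\xi^2\le C(\bE\xi)^2$. In particular, two such laws at distance at most $1/10$ have comparable second moments.

(F2) Brascamp--Lieb \cite{bl}: under a density $e^{-V}$ on a convex set, with $\nabla^2V\succ0$, we have $\Var f\le\bE\ps{\nabla f,(\nabla^2V)^{-1}\nabla f}$.

(F3) Klartag \cite{klartag}: the Poincar\'e constant of a log-concave law on $\bR^d$ is at most $C\log(2d)\|\Cov\|_{\rm op}$.

(F4) A minimum cost flow problem with $O(m)$ arcs and integer data bounded by $U$ is solved, with optimal prices, in expected time $m^{1+o(1)}\log^{O(1)}U$. See \cite{flow}, and \cite{bnw} for the prices. This is the only source of the $o(1)$ in Th.~\ref{main}. The preprint \cite{nearlin} replaces it by polylogarithmic factors.

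Finally, let $\rho\propto e^{-V}$ on $K$ with $V$ convex, and let $A=V(0)-\inf V$. Since $V((1-t)x)\le V(x)+tA$, we have $\rho((1-t)K)\ge(1-t)^Ne^{-tA}$. Hence
\begin{equation}\label{depth}
\rho\big(\textstyle\min_{\cC}s_e<t/W\big)\le t(N+A).
\end{equation}
For $\rho=\pi_\alpha$, we have $A\le\poly$.

\section{A Proximal Sampler for $\pi_\alpha$}\label{sec:prox}
Let $\Lambda(t)=t-1-\log t$ and
\[
D(x^\star,x)=\textstyle\sum_{e\in\cC}\Lambda\big(s_e(x^\star)/s_e(x)\big).
\]
Given $x$, draw independent Gamma variables $y_e$, $e\in\cC$, of shape $L$ and rate $s_e(x)$. Call their joint law $\mathsf K_x$. Then draw the next point from
\[
\pi^y\propto e^{-\Phi-\sum y_es_e}\textstyle\prod s_e^{L+\alpha}.
\]
This defines a Gibbs kernel $\mathsf P$ for $\pi_\alpha$. Note that $\KL(\mathsf K_x|\mathsf K_{x^\star})=LD(x^\star,x)$. Let $\cW(\nu)$ be the infimum of $\bE D(X^\star,X)$ over the couplings of $X^\star\sim\pi_\alpha$ and $X\sim\nu$.

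\begin{lemma}\label{evi}
$(L+\alpha)\cW(\nu\mathsf P)+\KL(\nu\mathsf P|\pi_\alpha)\le L\,\cW(\nu)$.
\end{lemma}
\begin{proof}
We use the transport inequality of \cite{bob,ce}. For a log-concave density $e^{-V}$ and any law $\eta$, there is a coupling of $X^\star\sim\eta$ and $X'\sim e^{-V}$ such that
\[
\bE[V(X^\star)-V(X')-\ps{\nabla V(X'),X^\star-X'}]\le\KL(\eta|e^{-V}).
\]
(The case of a domain follows from that of $\bR^N$ by Moreau approximation.)

Take any coupling $(X^\star,X)$, and draw $Y\sim\mathsf K_X$. By convexity, the relative entropy of $(X^\star,Y)$ with respect to $\pi_\alpha(dx)\mathsf K_x(dy)$ is at most $L\,\bE D(X^\star,X)$. By the chain rule, it equals
\[
\KL(\nu\mathsf K|\pi_\alpha\mathsf K)+\bE\KL\big(\mathrm{Law}(X^\star|Y)\,|\,\pi^Y\big).
\]
The first term is at least $\KL(\nu\mathsf P|\pi_\alpha)$. The transport inequality, applied given $Y$, bounds the second below by $(L+\alpha)\bE D(X^\star,X')$, with $X'\sim\nu\mathsf P$.
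\end{proof}

The next lemma is proven in Appendix~\ref{app:back}.
\begin{lemma}\label{back}
Let $0\le y_e\le e^{3L}$. At cost $\lesssim m^{1+o(1)}$, one can compute a point $\hat x$, coupled with $X\sim\pi^y$, such that $D(X,\hat x)\le e^{-10L}$ w.h.p.
\end{lemma}

\begin{prop}\label{cold}
For $\alpha\in[1/m,1]$, the law $\pi_\alpha$ can be produced at cost $\lesssim m^{1+o(1)}/\alpha$.
\end{prop}
\begin{proof}
Start at $0$. By \eqref{depth}, $\cW(\delta_0)\le\poly$. By Lem.~\ref{evi}, the exact chain is at negligible distance from $\pi_\alpha$ after $\lceil L^2/\alpha\rceil$ steps, and $\cW\le\poly$ throughout. By \eqref{depth} and Markov's inequality, its slacks exceed $e^{-2L}$ w.h.p. Hence $y_e\le e^{3L}$ w.h.p.

Replace each draw from $\pi^y$ by the point $\hat x$ of Lem.~\ref{back}. As $\KL(\mathsf K_{\hat x}|\mathsf K_X)$ is negligible, the successive vectors $y$ can be coupled with the exact ones. At the end, $\|\hat x-X\|_\infty\le e^{-4L}$ w.h.p., because of the box constraints. Output $\hat x+\xi$, with $\xi$ uniform on $[-e^{-3L},e^{-3L}]^N$. Its law is at negligible distance from that of $X+\xi$. The latter is at negligible distance from $\pi_\alpha$, since adding $\xi$ changes $\log\pi_\alpha$ negligibly on $\{\min s_e\ge e^{-L}\}$.
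\end{proof}

\section{The Ricochet Algorithm}\label{sec:algo}
\subsection{Scales and trees}
Fix a reference point $\bar x\in K$. Put $\ell_e=s_e(\bar x)$ on $\cC$ and $\ell_e=q_e^{-1/2}$ on $\cQ$. Define
\[
u_e=a_e/\ell_e,\quad\sigma_e(x)=\ps{u_e,x-\bar x},\quad H=\textstyle\sum_eu_eu_e^T .
\]
Let $z_e=1+\sigma_e=s_e/\ell_e$ on $\cC$, and $z_e=1$ on $\cQ$. For a law $\rho$, let $\kappa_e(\rho)=1+\bE_\rho z_e^{1/L-1}$.

We call $\bar x$ \emph{good} for $\pi_\alpha$ if, for all $e$,
\[
\bE\sigma_e^2\lesssim1,\qquad\bE z_e\gtrsim1,\qquad\ell_e\ge1/\poly .
\]
By (F1), this implies
\begin{equation}\label{anti}
\pi_\alpha(z_e\le t)\lesssim t,\qquad\kappa_e(\pi_\alpha)\lesssim1 .
\end{equation}
The average of $L$ independent samples is good w.h.p. Indeed, for $e\in\cC$, all the sampled slacks are below $L\,\bE s_e$ and one of them is above $\bE s_e$, by (F1). Moreover $\bE s_e\ge1/\poly$ by \eqref{depth}. For $e\in\cQ$, (F2) gives $\sd\sigma_e\le1$, and (F1) concludes.

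A \emph{frame} for $\rho$ is a matrix $B$ such that $\Cov(\rho)\lesssim BB^T$. We require $\lesssim N$ columns, $\lesssim1$ nonzero entries per row, and entries bounded by $\poly$. Frames will come from trees.

\begin{lemma}\label{tree}
Let $A\succ0$ be a sum of $O(m)$ terms $g\,a_ea_e^T$ with $g>0$. Let $A_S$ be the sum over a subset $S$ of these terms. At cost $\lesssim m$, one finds an $N\times N$ matrix $B$ with $O(\log 2N)$ nonzero entries per row such that
\[
BB^T\succeq A^{-1},\quad\tr(B^TAB)\lesssim m,\quad\tr(B^TA_SB)\lesssim|S| .
\]
\end{lemma}
\begin{proof}
The matrix $A$ is the Laplacian of a connected multigraph with a ground node. For the purpose of counting, repeat each edge of $S$ $\lceil m/|S|\rceil$ times with the same conductance. By \cite{eest}, a spanning tree of total stretch $\lesssim m$ is found in time $\lesssim m$. Its grounded Laplacian $T$ satisfies $T\preceq A$, and the stretch of an edge is $g\,a_e^TT^{-1}a_e$.

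It remains to factor $T^{-1}=BB^T$. Let $I$ be a connected set of non-ground nodes, $T_I$ the principal submatrix, and $j$ a centroid of $I$. Then $T_I^{-1}=bb^T+\bigoplus_{I'}T_{I'}^{-1}$. Here $I'$ ranges over the components of $I\setminus\{j\}$, and $b$ is the $j$th column of $T_I^{-1}$ divided by $(T_I^{-1})_{jj}^{1/2}$. The vector $b$ is computed in time $O(|I|)$. The recursion has depth $O(\log2N)$.
\end{proof}

\subsection{The bouncing particle}
For $\alpha\in(0,1]$ and $\beta\in[0,1]$, let
\[
\psi_e(\sigma)=\begin{cases}\alpha\Lambda(1+\sigma)+\beta\sigma^2/2,&e\in\cC,\\(1+\beta)\sigma^2/2,&e\in\cQ,\end{cases}
\]
and consider on $K$ a law
\begin{equation}\label{form}
\rho\propto\exp\big(-\ps{\vartheta,x}-\textstyle\sum_e\psi_e(\sigma_e(x))\big).
\end{equation}
The law $\pi_\alpha$ has this form with $\beta=0$. Let $\hat\rho$ be the law of $(x,h)$, where $x\sim\rho$ and the variables $h_e-\psi_e(\sigma_e(x))$ are independent standard exponentials. The next result is proven in Appendix~\ref{app:dyn}.

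\begin{prop}\label{dyn}
Assume that $\bE_\rho\sigma_e^2\lesssim1$ and $\kappa_e(\rho)\le e^{L/2}$ for all $e$. Let $B$ be a frame for $\rho$. There are a law $\mu\le2\hat\rho$, at negligible distance from $\hat\rho$, and a Markov kernel $Q$ preserving $\mu$, such that:
\begin{enumerate}
\item $\|Qf-\mu(f)\|_{L^2(\mu)}$ is negligible, uniformly over $|f|\le1$;
\item a step of $Q$ from $\mu$ is produced at cost $\lesssim\sum_e\kappa_e(\rho)(1+|B^Tu_e|)$.
\end{enumerate}
\end{prop}
Call a law \emph{warm} for $\rho$ if it is at most $e\rho$, up to a negligible mass. Its lift is then at most $3\mu$, up to a negligible mass. One step of $Q$ therefore turns a warm law into $\rho$, at the above cost.

\subsection{Learning a frame}
The following lemma shows that a few Hessians suffice to dominate a covariance matrix.

\begin{lemma}[Sampled Brascamp--Lieb inequality]\label{sbl}
Let $Y$ have a smooth log-concave density $e^{-\Psi}$ on $\bR^N$, with covariance $\Gamma$. Let $A\succeq0$ be a random matrix with $\bE[A|Y]\preceq\nabla^2\Psi(Y)$. Let $A_1,\ldots,A_{L^2}$ be independent copies of $A$. Then $\Gamma\lesssim\sum_i(A_i+\Gamma^{-1})^{-1}$ w.h.p.
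\end{lemma}
\begin{proof}
We may assume $\bE Y=0$ and $\Gamma=I$. Let $\mathsf L=\Delta-\nabla\Psi\cdot\nabla$. For $g\in C_c^\infty$, Bochner's formula and (F3) give
\[
\bE\ps{\nabla g,(A+I)\nabla g}\le CL\,\bE(\mathsf Lg)^2 .
\]
For a unit vector $\theta$, integration by parts and the Cauchy--Schwarz inequality then give
\begin{align*}
\bE[-\ps{\theta,Y}\mathsf Lg]&=\bE\ps{\theta,\nabla g}\\
&\le\big(\bE\ps{\theta,(A+I)^{-1}\theta}\cdot CL\,\bE(\mathsf Lg)^2\big)^{1/2}.
\end{align*}
The functions $\mathsf Lg$ are dense in the centered part of $L^2$ \cite{cfm}. Letting $-\mathsf Lg\to\ps{\theta,\cdot}$, we get $\bE(A+I)^{-1}\succeq I/(CL)$. Since $(A+I)^{-1}\preceq I$, the matrix Chernoff bound \cite{tropp} applies, with failure probability $Ne^{-cL}$.
\end{proof}

Let $\bar x$ be good for $\pi_\alpha$, and set
\[
\gamma=\alpha^{1/10},\qquad\delta=\gamma^3,\qquad r=\lceil\gamma^{-4}\rceil .
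\]
Given $X\sim\pi_\alpha$, the procedure \textsc{Learn} does the following.
\begin{enumerate}
\item Observe $Y=X+\mathcal N(0,(\gamma H)^{-1})$. The law $\rho_Y$ of $X$ given $Y$ has the form \eqref{form} with $\beta=\gamma$. It involves only $\gamma HY=\gamma HX+\sqrt\gamma\sum_e\xi_eu_e$, with standard Gaussian $\xi_e$.
\item Apply Lem.~\ref{tree} to $\gamma H$. By (F2), this gives a frame for $\rho_Y$. Run $r$ steps of the kernel $Q$ for $\rho_Y$ from $X$. For $e\in\cC$, let $\hat w_e$ be $(r\delta)^{-1}$ times the number of steps ending with $z_e\le2\delta$. Put $\hat w_e=1$ on $\cQ$, and $H_w=\sum_e\hat w_eu_eu_e^T$.
\item Let $M=H+\gamma^{-2}H_w$. Keep each term of $H$ independently, with a probability of order $\min(1,L\,u_e^TM^{-1}u_e)$, and divide it by this probability. Call $S$ the set of kept terms and $\tilde H$ their sum.
\item Apply Lem.~\ref{tree} to $\alpha(\tilde H+H_w/\delta)$ and $S$, and return the resulting matrix.
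\end{enumerate}
Step 3 is the effective resistance sampling of \cite{ss}. It has cost $\lesssim m$. By \cite{tropp}, w.h.p.,
\begin{equation}\label{sparse}
M/2\preceq\tilde H+\gamma^{-2}H_w\preceq2M .
\end{equation}

\begin{prop}\label{learn}
Let $\alpha\ge1/(2mL)$. Run \textsc{Learn} on $L^2$ independent samples of $\pi_\alpha$, and let $B$ be the concatenation of the outputs. This has cost $\lesssim m\alpha^{-9/20}$. On an event $\mathcal E$ that holds w.h.p., $B$ is a frame for $\pi_\alpha$, and
\[
\bE\big[1_{\mathcal E}\textstyle\sum_e|B^Tu_e|\big]\lesssim m\alpha^{-9/20}.
\]
\end{prop}
This proposition is proven in Sec.~\ref{sec:prf}.

\subsection{Main Algorithm}
The algorithm maintains two groups of $L+L^2$ points. It is summarized in Table~\ref{tab}.

\begin{table}[t]
\caption{The Ricochet algorithm.}\label{tab}
\hrule\smallskip
\begin{enumerate}
\item Set $\alpha=m^{-10/21}$. Draw all the points independently by Prop.~\ref{cold}.
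\item While $\alpha>1/(mL)$:
\begin{enumerate}
\item set $\alpha'=\alpha\big(1-L^{-2}(1+m\alpha)^{-1/2}\big)$;
\item from the second group, compute $\bar x$ (with $L$ points) and $B$ (with the other $L^2$ points), leaving these points unchanged;
\item move each point of the first group by one step of $Q$ for $\pi_{\alpha'}$;
\item repeat (b) and (c) with the groups exchanged, and set $\alpha=\alpha'$.
\end{enumerate}
\item Accept each point with probability $\min(1,e^{-1}\prod_{\cC}s_e^{-\alpha})$. Return the first accepted one.
\end{enumerate}
\smallskip\hrule
\end{table}

\begin{proof}[Proof of Th.~\ref{main}]
Let $\mathcal A(\alpha)$ be the logarithm of the normalizing constant of $\pi_\alpha$. By (F2), $\mathcal A''(\alpha)=\Var(\sum\log s_e)\le m/\alpha$. With $\Delta=\alpha-\alpha'$, Taylor's formula gives
\[
\log\int\Big(\frac{d\pi_\alpha}{d\pi_{\alpha'}}\Big)^{L}d\pi_\alpha\le2L^2\Delta^2m/\alpha\le1 .
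\]
By Markov's inequality, $\pi_\alpha$ is warm for $\pi_{\alpha'}$. Likewise $\KL(\pi_\alpha|\pi_{\alpha'})=O(L^{-4})$, so the two laws are at distance at most $1/10$. By (F1), a good reference and a frame for $\pi_\alpha$ remain so for $\pi_{\alpha'}$.

Assume that the points are independent with law $\pi_\alpha$. Condition on the second group and on the learning runs. By Prop.~\ref{dyn} and~\ref{learn}, the first group is mapped to independent samples of $\pi_{\alpha'}$. Their conditional law does not depend on the conditioning. The same argument then applies to the second group, the learning being done at $\alpha'$. By \eqref{anti}, the stage has cost $\lesssim m\alpha^{-9/20}$. The hidden factors do not accumulate, since $\bar x$ and $B$ are rebuilt from the samples at each stage.

Halving $\alpha$ takes $\lesssim\sqrt{1+m\alpha}$ stages. Hence Step 2 has cost
\[
\lesssim m^{3/2}\,(m^{-10/21})^{1/20}+m^{29/20}\lesssim m^{31/21}.
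\]
Step 1 has cost $\lesssim m^{31/21+o(1)}$. In Step 3, the acceptance probability is at least $e^{-2}$. An accepted point has a law proportional to $\pi_0\min(1,e\prod s_e^\alpha)$. By \eqref{depth}, the minimum equals $1$ w.h.p.\ under $\pi_0$.

The total error is negligible, hence at most $\varepsilon/2$ when $C_0$ is large. Let $T$ be the total cost, and stop the algorithm after $2T/\varepsilon$ operations. The error is then at most $\varepsilon$, and the expected time is at most $2T$.
\end{proof}

\section{Examples}\label{sec:ex}
\subsection{Trend Filtering and Inpainting}
Take $F(x)=\|x-y\|^2/(2\varsigma^2)$ and $\phi_e(x,x')=w_e|x-x'|$ in \eqref{gibbs}. For each edge $e=\{i,j\}$, add a node $t_e$, the constraints $t_e>x(i)$ and $t_e>x(j)$, and the linear term $w_e(2t_e-x(i)-x(j))$. Integrating out $t_e$ restores the TV term. The point $x=0$, $t_e=1$ is interior, and is taken as the origin.

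A log-concave density $e^{-\Phi}$ in dimension $d$ satisfies $\bE\Phi\le\inf\Phi+d$. By Markov's inequality, we may thus restrict to a box of polynomial size, with an error $\varepsilon$. Th.~\ref{main} then samples the TV posterior in time $(N+|E|)^{31/21+o(1)}$. The dependence on $\varsigma^{\pm1}$, $w_e^{\pm1}$, $\|y\|_\infty$ and $1/\varepsilon$ is polylogarithmic.

Any convex piecewise linear potential is an affine function plus a sum of hinges, and is treated in the same way. Laplacian terms belong to $\cQ$. In inpainting, the observed nodes are replaced by constants.

\subsection{Linear Extensions}
Given an acyclic digraph, impose $0<x(i)<1$ for each node and $x(i)<x(j)$ for each arc. A topological order gives a point with slacks at least $1/(N+1)$. Sorting a uniform point of this polytope gives a uniform linear extension \cite{stanley}. The time is again $(N+|E|)^{31/21+o(1)}$.

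\section{Proof of Prop.~\ref{learn}}\label{sec:prf}
Write $\bE_y$ for the expectation under $\rho_y$, and $\Sigma_y$ for its covariance. Call $y$ \emph{regular} if $|y|\le e^L$ and, for all $e$,
\[
\bE_y\sigma_e^2\le2L^2\bE\sigma_e^2,\qquad\kappa_e(\rho_y)\le e^{L/2}.
\]
By (F1), \eqref{anti} and Markov's inequality, $Y$ is regular w.h.p. Prop.~\ref{dyn} then applies to $\rho_Y$. Up to a negligible error, we may assume that the $r$ steps form a stationary trajectory, with marginal at most $2\rho_Y$.

The frame of Step 2 has $\sum_e|B^Tu_e|\lesssim m/\sqrt\gamma$ by the Cauchy--Schwarz inequality. Moreover $\bE\kappa_e(\rho_Y)=\kappa_e(\pi_\alpha)\lesssim1$. So \textsc{Learn} has cost $\lesssim rm/\sqrt\gamma\lesssim m\alpha^{-9/20}$. Below, all expectations are restricted to regular $Y$.

\subsection{The output is a frame}
Let $e^{-\Psi}$ be the density of $Y$, and $\mathsf G=\gamma H$. Then $\nabla^2\Psi(y)=\mathsf G-\mathsf G\Sigma_y\mathsf G$. The Hessian of $-\log\pi_\alpha$ is $\mathsf H=\sum_ev_eu_eu_e^T$, where $v_e=\alpha/z_e^2$ on $\cC$ and $v_e=1$ on $\cQ$. By (F2), $\Sigma_y\preceq\bE_y(\mathsf H+\mathsf G)^{-1}$. Hence, for all $\xi$,
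\begin{align*}
\ps{\xi,\nabla^2\Psi(y)\xi}&\ge\bE_y\min_\eta\big(\ps{\eta,\mathsf H\eta}+\ps{\xi-\eta,\mathsf G(\xi-\eta)}\big)\\
&\ge\tfrac12\textstyle\sum_e\bE_y[\min(v_e,\gamma)]\,\ps{u_e,\xi}^2 ,
\end{align*}
where the last line minimizes each term separately.

For $e\in\cC$, let $p_e=\rho_y(z_e\le2\delta)$. Since $\gamma\ge\alpha/\delta^2$, the coefficient $\bE_y\min(v_e,\gamma)$ is at least $\alpha p_e/(4\delta^2)$. For regular $y$ it is also $\gtrsim\alpha$, and $\bE[\hat w_e|Y=y]\le2p_e/\delta$. For $e\in\cQ$, the coefficient is $\gamma\ge\alpha/\delta$.

Put $A=\alpha(H+H_w/\delta)$ if $Y$ is regular, and $A=0$ otherwise. We have shown that $\bE[A|Y]\lesssim\nabla^2\Psi(Y)$. By Lem.~\ref{sbl}, w.h.p.,
\[
\Cov(\pi_\alpha)\preceq\Cov(Y)\lesssim\textstyle\sum_iA_i^{-1}.
\]
By \eqref{sparse} and $\gamma^{-2}\le1/\delta$, we have $\alpha(\tilde H+H_w/\delta)\preceq2A$. So the $i$th output satisfies $B_iB_i^T\succeq A_i^{-1}/2$, and $B$ is a frame. Its entries are at most $\poly$, because all conductances are at least $1/\poly$.

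\subsection{The nearly tight constraints span most directions}
Fix a regular $y$. We first claim that, w.h.p.,
\begin{equation}\label{freq}
p_e/\delta\lesssim\hat w_e+\gamma\qquad(e\in\cC).
\end{equation}
This is clear if $p_e\le1/r$. Otherwise, cut the run into blocks of $\lceil L/p_e\rceil$ steps. Apply Prop.~\ref{dyn}-1) successively to the steps of a block. The probability that the block misses $\{z_e\le2\delta\}$ is at most $e^{-L}$ plus a negligible term. So there are at least $rp_e/(2L)-1$ visits w.h.p., which gives \eqref{freq}.

Write $\rho_y\propto e^{-\Phi_y}\prod z_e^\alpha$ with $\Phi_y$ quadratic. For $b\in\bR^{\cC}$, let
\[
Z(b)=\int e^{-\Phi_y}\textstyle\prod_{\cC}(z_e+b_e)_+^\alpha\,dx .
\]
By Pr\'ekopa's theorem, $\log Z$ is concave. Let $w\ge0$ be a supergradient at $0$. Moving only the $e$th wall inward by $\delta$ multiplies $Z$ by at least $(1-p_e)2^{-\alpha}$. If $p_e\le1/2$, it follows that $\delta w_e\le2p_e+\alpha$. With \eqref{freq},
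\begin{equation}\label{force}
w_e\lesssim\hat w_e+\gamma\quad\text{whenever }p_e\le1/2 .
\end{equation}

For $\lambda\in(0,1]$, let $n(\lambda)$ be the number of eigenvalues of $H^{-1}H_w$ that are at most $\lambda$. Intersect the span of their eigenvectors with the hyperplanes $u_e^\perp$ for which $p_e>1/2$. Call $\mathcal V$ this space, and $P$ the $H$-orthogonal projection onto it. Then
\[
n(\lambda)\le\dim\mathcal V+2\textstyle\sum_ep_e .
\]
We bound $\dim\mathcal V$ by dilating along $\mathcal V$. With $P$ fixed, let $Tx=x+P(x-\bE_yx)$. Let $\xi_e=\ps{u_e,Tx-x}$, with standard deviation $d_e$ under $\rho_y$. Put $\Theta=\tr(H\Sigma_y)\lesssim m$. Since $P^THP\preceq H$ and $P^TH_wP\preceq\lambda H$,
\begin{equation}\label{de}
\textstyle\sum_ed_e^2\le\Theta,\qquad\sum_e\hat w_ed_e^2\le\lambda\Theta .
\end{equation}
Take $b_e=L^2d_e$. By (F1), the event $\mathcal F=\{|\xi_e|\le b_e\ \forall e\in\cC\}$ fails with probability at most $me^{1-L^2}$. On $\mathcal F$, we have $z_e(Tx)+b_e\ge z_e(x)$. The change of variables $x\mapsto Tx$ gives
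\[
Z(b)/Z(0)\ge2^{\dim\mathcal V}\,\bE_y\big[1_{\mathcal F}e^{\Phi_y(x)-\Phi_y(Tx)}\big].
\]
The exponent is bounded by $e^{O(L)}$ on $K$, so conditioning on $\mathcal F$ changes its mean by $O(1)$. By Jensen's inequality and concavity,
\[
\dim\mathcal V\cdot\log2\le\ps{w,b}+\bE_y[\Phi_y(Tx)-\Phi_y(x)]+O(1).
\]
The map $T$ preserves the mean, so only the quadratic part of $\Phi_y$ contributes. The term $\gamma H$ contributes at most $3\gamma\Theta/2$. By \eqref{de}, the terms of $\cQ$ contribute at most
\[
\textstyle\sum_{\cQ}(d_e\sd\sigma_e+d_e^2/2)\le2\sqrt\lambda\,\Theta .
\]
Next, $d_e=0$ when $p_e>1/2$. So \eqref{force} and \eqref{de} give
\[
\ps{w,b}\lesssim\big(\lambda m\textstyle\sum_e\hat w_e\big)^{1/2}+\gamma m .
\]
By \eqref{anti}, $\bE p_e\lesssim\delta$ and $\bE\hat w_e\lesssim1$. The event \eqref{freq} fails with negligible probability, and $n(\lambda)\le N$ always. Altogether,
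\begin{equation}\label{count}
\bE\,n(\lambda)\lesssim(\sqrt\lambda+\gamma)\,m .
\end{equation}

\subsection{The speeds are small}
Group the eigenvalues of $H^{-1}H_w$ dyadically, starting from $\gamma^2$. By \eqref{count},
\[
\bE\tr(HM^{-1})\le2\gamma^2N+\!\!\sum_{j\ge0:\,2^j\gamma^2\le1}\!\!2^{1-j}\,\bE n(2^j\gamma^2)\lesssim\gamma m .
\]
Hence $\bE|S|\lesssim\gamma m$. By \eqref{sparse} and Lem.~\ref{tree}, each output satisfies
\begin{align*}
\tr(B_i^THB_i)&\le2\tr\big(B_i^T(\tilde H+\gamma^{-2}H_w)B_i\big)\\
&\lesssim(|S|+\delta\gamma^{-2}m)/\alpha .
\end{align*}
The last expression has expectation $\lesssim\gamma m/\alpha$. By the Cauchy--Schwarz inequality, the expected value of $\sum_e|B^Tu_e|$ is $\lesssim m\sqrt{\gamma/\alpha}=m\alpha^{-9/20}$. This completes the proof.

\section{Conclusion}
Sampling a regularized model over an arbitrary graph was shown to be possible in time $m^{3/2-1/42+o(1)}$. The result concerns worst-case complexity in real arithmetic, and no claim of practical efficiency is made. The exponent is unlikely to be optimal. Stages of almost linear cost would give $4/3$ with the same scheme. Whether sampling is as fast as minimization remains open.

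\appendices
\section{Proof of Lem.~\ref{back}}\label{app:back}
Let $t=L+\alpha$ and $\Phi^y=\Phi+\sum y_es_e$. Let $\epsilon$ be a small absolute constant, and $I=[1-\epsilon,1+\epsilon]$. Sums and products range over $\cC$.

\subsection{A stationary chain with Gaussian steps}
Let the $\omega_e$ be independent, with density proportional to $\omega^{-t-1}e^{-t(\omega-3/2)^2}$ on $I$. The logarithm of this density has a second derivative of order $-t$, and its mode is $1+O(1/t)$. So $|\omega_e-1|\le\epsilon/2$ w.h.p., and $\omega_e$ is drawn by rejection at cost $\lesssim1$.

If $x^\star\sim\pi^y$ and $r^\star_e=s_e(x^\star)/\omega_e$, the pair $(x^\star,r^\star)$ has a density proportional to
\[
e^{-\Phi^y(x)}\textstyle\prod r_e^{t-1}e^{-t(s_e(x)/r_e-3/2)^2}1\{s_e(x)/r_e\in I\}.
\]
Given $r^\star$, the law of $x^\star$ is thus a Gaussian $\mathsf g$ conditioned on a set $\mathcal B$. Define $\mathcal B'$ in the same way with $\epsilon/2$. W.h.p., $\mathsf g(\mathcal B')\ge\frac34\mathsf g(\mathcal B)$.

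In coordinates where $\mathsf g$ is standard, $\mathcal B$ contains the $\epsilon\sqrt{t/2}$-neighborhood of $\mathcal B'$. If $\mathsf g(\mathcal B')\le1/2$, Gaussian isoperimetry would give $\mathsf g(\mathcal B)\ge\frac32\mathsf g(\mathcal B')$, a contradiction. So $\mathsf g(\mathcal B')>1/2$, and isoperimetry shows that $1-\mathsf g(\mathcal B)$ is negligible.

A draw from $\mathsf g$ is obtained by minimizing
\[
\tilde\Phi(x)+t\textstyle\sum\big[(s_e(x)/r^\star_e-3/2)^2+\zeta_es_e(x)/r_e^\star\big].
\]
Here $\zeta_e\sim\mathcal N(0,2/t)$, and $\tilde\Phi$ is $\Phi^y$ plus the terms $\sqrt{q_e}\,\xi_es_e$, $e\in\cQ$, with standard Gaussian $\xi_e$. This defines a stationary Gibbs chain for $\pi^y$. W.h.p., its next point $x^{\star\prime}$ is this minimizer, it lies in $\mathcal B$, and all $|\zeta_e|\le\epsilon$.

\subsection{A contracting version}
Let $\chi(v)=(\bar v-1)^2/\bar v$, where $\bar v$ is the projection of $v$ onto $I$. From any $x\in K$, with the same $\omega,\zeta,\xi$, put $r_e=s_e(x)/\omega_e$ and
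\[
f_e(s)=\frac{2t}s-\frac t{r_e}\big(1+\zeta_e+2\chi(s/r_e)\big).
\]
This function is decreasing. Let $x'$ be the minimizer of $\tilde\Phi+\sum g_e(s_e)$, where $g_e'=-f_e$. For $s/r_e\in I$, we have $f_e(s)=(t/r_e)(3-2s/r_e-\zeta_e)$. So the same rule, applied to $x^\star$, gives $x^{\star\prime}$ w.h.p.

Drop the index $e$. Put $\varrho=s(x^\star)/s(x)$ and $\varrho'=s(x^{\star\prime})/s(x')$. Put also $v^\star=s(x^{\star\prime})/r^\star\in I$ and $v=s(x')/r=v^\star\varrho/\varrho'$. Let $f$ and $f^\star$ be the values of the two functions $f_e$ at $s(x')$ and $s(x^{\star\prime})$. The optimality conditions and the convexity of $\tilde\Phi$ give $\sum(f-f^\star)(s(x')-s(x^{\star\prime}))\ge0$. With $S(\varrho')=\varrho'+1/\varrho'-2=\Lambda(\varrho')+\Lambda(1/\varrho')$, this reads
\begin{multline*}
2\sum S(\varrho')\le\sum v^\star(1+\zeta+2\chi(v))(\varrho-1)(1-1/\varrho')\\
+2\sum v^\star(\chi(v)-\chi(v^\star))(1-1/\varrho').
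\end{multline*}
In the first sum, the coefficient lies in $[0,1+C\epsilon]$, and
\[
(\varrho-1)(1-1/\varrho')=\Lambda(\varrho)+\Lambda(1/\varrho')-\Lambda(\varrho/\varrho').
\]
In the second, $|\chi(v)-\chi(v^\star)|\le C\epsilon a$, with $a=\min(1,|\log\varrho|+|\log\varrho'|)$. We have $a^2\le6\Lambda(\varrho)+6\Lambda(\varrho')$. Distinguishing whether $\varrho'\ge1/2$, we also have $a|1-1/\varrho'|\le a^2+2S(\varrho')$. For small $\epsilon$, we conclude that
\[
D(x^{\star\prime},x')\le\tfrac35D(x^\star,x).
\]

Start at $x=0$. By \eqref{depth}, the stationary slacks exceed $e^{-4L}/W$ w.h.p. So $D\le\poly$ initially, and the slacks of the iterates stay above $e^{-5L}$. If each $x'$ is computed within $e^{-25L}$, then $O(L)$ steps give $D\le e^{-10L}$.

\subsection{Reduction to flows}
Extend $g_e$ affinely below $e^{-6L}$ and above $e^L$. This does not change $x'$. The objective is now a sum of $e^{O(L)}$-Lipschitz convex functions of the $\ps{a_e,x}$, and it is $(1/\poly)$-strongly convex near $x'$. It thus suffices to minimize it up to an error $e^{-CL}$.

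Add steep penalties outside the box, interpolate on a grid, round the slopes, and rescale. The problem becomes the minimization of $\sum h_e(\ps{a_e,x})$. Each $h_e$ is convex and piecewise linear, with integer slopes and breakpoints of size $e^{O(L)}$. Let $(x^\circ,f^\circ)$ be an optimal primal-dual pair, and write $\tau_e=\ps{a_e,x}$.

Keep an integer point $\hat x$ and integers $\hat f_e\in\partial h_e(\hat\tau_e)$. Round the differences between the slopes of $h_e$ and $\hat f_e$ away from zero, to magnitudes in $\{0,1,2,3,4,6,8,12,\ldots\}$. The rounded functions have $O(L)$ pieces, which are found by bisection. Their sum is minimized through the dual of a minimum cost flow problem with $O(mL)$ arcs. By (F4), we get an integer primal-dual solution $(x,\tilde f)$.

Let $f_e$ be the projection of $\tilde f_e$ onto $\partial h_e(\tau_e)$. Then $\tilde f_e-f_e=\theta_e(f_e-\hat f_e)$ with $\theta_e\in[0,1/2]$. Put
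\[
\mathcal D_e=h_e(\tau_e^\circ)-h_e(\tau_e)-f_e(\tau_e^\circ-\tau_e)\ge0,
\]
and define $\hat{\mathcal D}_e$ likewise with $(\hat x,\hat f)$. By convexity, $(f_e-\hat f_e)(\tau_e^\circ-\tau_e)\le\hat{\mathcal D}_e$. Since $\sum\tilde f_ea_e=\sum f_e^\circ a_e=0$, the optimality gap at $x$ satisfies
\begin{align*}
\text{gap}+\textstyle\sum\mathcal D_e&=\textstyle\sum(f_e-f_e^\circ)(\tau_e-\tau_e^\circ)\\
&=\textstyle\sum\theta_e(f_e-\hat f_e)(\tau_e^\circ-\tau_e)\le\frac12\sum\hat{\mathcal D}_e .
\end{align*}
Hence $O(L)$ rounds reach the required accuracy. The lemma follows.

\section{Proof of Prop.~\ref{dyn}}\label{app:dyn}
\subsection{Soft walls}
Let $w=(x,h)$ and $g_e=h_e-\psi_e(\sigma_e)$. On the convex set $\Omega=\{x\in K,\ g_e>0\ \forall e\}$, we have $\hat\rho\propto e^{-\ps{\bar\vartheta,w}}$, with $\bar\vartheta=(\vartheta,1,\ldots,1)$. Define
\[
U_e=\frac{e^{-3L}}{g_ez_e},\quad U=\textstyle\sum_eU_e,\quad V=\ps{\bar\vartheta,w}+U,\quad\mu\propto e^{-V}.
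\]
Each $\log U_e$ is convex, and $V$ tends to infinity at $\partial\Omega$ and at infinity. Under $\hat\rho$, all the $g_e$ and $z_e$ exceed $e^{-L}$ w.h.p., and then $U\le me^{-L}$. So $\mu\le2\hat\rho$, the two laws are at negligible distance, and $\mu(U)$ is negligible.

Since $\psi_e'^2/\psi_e''\le3\sigma_e^2$, (F2) gives
\[
\Var_\rho\big(\textstyle\sum\theta_e\psi_e(\sigma_e)\big)\le3\sum\theta_e^2\,\bE_\rho\sigma_e^2\lesssim|\theta|^2 .
\]
Hence $\Cov(\mu)\lesssim\sB\sB^T$, where $\sB=B\oplus I$. By (F3), there is a known $\theta\gtrsim1$ such that $\theta^{-2}$ bounds the Poincar\'e constant of $\mu$ in the metric $(\sB\sB^T)^{-1}$. The same holds for the restrictions of $\mu$ to $\Omega_k=\{V<k\}$, for large $k$.

Put $\Xi_e=(1+1/g_e)(1+1/z_e+|\sigma_e|)$. As a function of $(\sigma_e,h_e)$, $\log U_e$ has a gradient of norm at most $C\Xi_e$. Both $U_e$ and $\Xi_e$ change by at most a constant factor when $(\sigma_e,h_e)$ moves by $c/\Xi_e$. Using $(1+u)e^{-u}\le2u^{-1/L}$ and the independence of $g_e$ and $x$ under $\hat\rho$,
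\begin{equation}\label{rate}
\bE_\mu[(1+U_e)\Xi_e]\le C\,\bE_{\hat\rho}[(g_ez_e)^{1/L}\Xi_e]\lesssim\kappa_e(\rho).
\end{equation}
Also, $\Xi_e$ is bounded by a multiple of $(1+h_e)U_e$, so $\nabla V\in L^2(\mu)$. Fix a smooth $\zeta:\bR\to[0,1]$, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Then $\zeta_k=\zeta(V-k)$ tends to $1$, and $\|\nabla\zeta_k\|_{L^2(\mu)}\to0$.

\subsection{The process}
Between bounces, $\dot w=\sB p$ and $\dot p=-\sB^T\bar\vartheta$. Let $n_e=\sB^T\nabla U_e(w)$. At rate $\ps{p,n_e}_+=(\dot U_e)_+$, the momentum $p$ is reflected in the hyperplane $n_e^\perp$. Let $\bar\mu=\mu\otimes\mathcal N(0,I)$.

For fixed bounce times and labels, the motion preserves the Lebesgue measure and $\ps{\bar\vartheta,w}+|p|^2/2$. The increment of $U$ is $\int\sum(\dot U_e)_+-\int\sum(\dot U_e)_-$. Hence a path and its time reversal have the same weight under $\bar\mu$. It follows that $\bar\mu$ is subinvariant, and that the adjoint semigroup is obtained by flipping $p$.

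The process can only explode by converging to $\partial\Omega$. Dynkin's formula for $\zeta_k$ and subinvariance show that it survives up to time $t$ with probability at least $\mu(\zeta_k)-t\|\sB^T\nabla\zeta_k\|_{L^2(\mu)}$, which tends to $1$. Thus $\bar\mu$ is invariant.

A \emph{run} draws a fresh Gaussian $p$ and follows the process for an exponential time of rate $\theta$. The kernel $Q$ consists of $L$ runs.

\subsection{Mixing}
Change variables so that $\sB\sB^T=I$, and put $v=\sB p$. Let $\cL$ be the generator on $L^2(\bar\mu)$, and $J=\theta(\theta-\cL)^{-1}$. Let $f$ be a centered function of $w$ with $|f|\le1$. Put $\xi=f-J^*f$. By the flip symmetry, one run maps $f$ to $\bE[J^*f|w]$. Since resolvents of dissipative operators are firmly nonexpansive, the squared norm of this image is at most $\|f\|^2-\|\xi\|^2$. We show that
\begin{equation}\label{gap}
\|f\|\le3\|\xi\|+4\sqrt{\mu(U)} .
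\end{equation}
Each run then shrinks the norm by a constant factor until it is negligible, which proves 1).

By approximation, $f$ may be taken smooth. Let $f_k$ be $f$ minus its mean on the smooth bounded convex set $\Omega_k$. Solve $\Delta\varphi-\nabla V\cdot\nabla\varphi=f_k$ on $\Omega_k$, with Neumann conditions. With norms on $\Omega_k$, the Poincar\'e inequality gives $\|\nabla\varphi\|\le\|f_k\|/\theta$. The weighted Reilly formula \cite{km} and convexity give
\[
\int_{\Omega_k}\big(\|\nabla^2\varphi\|_F^2+\ps{\nabla\varphi,\nabla^2U\nabla\varphi}\big)d\mu\le\|f_k\|^2 .
\]
The function $F=\zeta_k\ps{v,\nabla\varphi}$ has compact support in $w$, and lies in the domain of $\cL$. A direct computation gives
\[
\cL F=\zeta_k(f_k+R_1+R_2)+\ps{v,\nabla\zeta_k}\ps{v,\nabla\varphi},
\]
where $R_1=\ps{v,\nabla^2\varphi\,v}-\Delta\varphi$ and
\[
R_2=\textstyle\sum_e\big(1-2\ps{p,n_e/|n_e|}_+^2\big)\ps{\nabla U_e,\nabla\varphi}.
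\]
Both $R_1$ and $R_2$ are centered given $w$, and $\|R_1\|^2\le2\|f_k\|^2$. Since $\log U_e$ is convex, $\nabla U_e\nabla U_e^T\preceq U_e\nabla^2U_e$. The Cauchy--Schwarz inequality then gives $\|R_2\|_{L^1}\le2\sqrt{\mu(U)}\|f_k\|$. The last term of $\cL F$ tends to $0$ in $L^1$.

From $J\cL F=\theta(JF-F)$, we get
\[
\ps{f,\cL F}=\ps{\xi,\cL F-\theta F}.
\]
The left side tends to $\|f\|^2$. As $|\xi|\le2$, the right side is at most $(\sqrt3+1)\|\xi\|\|f\|+4\sqrt{\mu(U)}\|f\|+o(1)$. This proves \eqref{gap}.

\subsection{Simulation}
We first show that $\|p\|_\infty\le L$ during a stationary run, w.h.p. The coordinates of $p$ are affine between bounces, so it suffices to consider the bounces and the two ends of the run. Reflections preserve the Gaussian law. Hence the expected number of bounces just before or after which $\|p\|_\infty>L$ is at most
\[
2\theta^{-1}\textstyle\sum_e\bE_\mu|n_e|\;\bP(\|p\|_\infty>L)^{1/2}.
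\]
This is negligible by \eqref{rate}. While the bound on $p$ holds, the speed of $(\sigma_e,h_e)$ is at most a known $c_e\lesssim1+|B^Tu_e|$.

Write $w(t)=w(0)+\sB\int_0^tp$. Store each coordinate of $p$ and of its integral with the time of its last update. As the rows of $\sB$ are sparse, evaluating $(\sigma_e,h_e)$ or performing a bounce takes $\lesssim1$ operations.

Each $e$ has a wake-up time in a priority queue. When $e$ wakes up, we compute $U_e$ and $\Xi_e$. During a window of length $c/(c_e\Xi_e)$, its bounce rate is at most $\bar\lambda=Cc_eU_e\Xi_e$, whatever the other bounces are. The next wake-up is the end of this window, or the ring of an exponential clock of rate $\bar\lambda$ if it comes first. In the latter case, a bounce occurs with probability equal to the true rate divided by $\bar\lambda$. This thinning is exact as long as $\|p\|_\infty\le L$.

Each full window contributes at least a positive constant to $\int c_e\Xi_e\,dt$. The clock rings have an intensity at most $Cc_eU_e\Xi_e$. By stationarity and \eqref{rate}, the expected number of wake-ups of $e$ in a run is $\lesssim c_e\kappa_e(\rho)$. Initializing a run takes $\lesssim m$ operations. This proves 2).

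\end{document}
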